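# An O(h)-Competitive Strategy for the Online Watchman Route in a Polygon with Holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the *polygon exploration problem*, a robot with vision starts on the boundary of an unknown polygon and must see all of it and return. Its tour is compared with the shortest watchman route through the starting point. A constant competitive ratio is known for simple polygons. In 1991, Deng, Kameda and Papadimitriou conjectured that the ratio is also bounded for every fixed number $h$ of holes. This has been open even for $h=1$, and the best result so far is a ratio of $(h+c)!$ for a robot that can tell the holes apart by colour. We prove the conjecture with a deterministic $O(h+1)$-competitive strategy that uses no colours and does not know $h$. We also show that no deterministic strategy has ratio $o(h)$.

## 1 Introduction

A basic question about a robot with vision is how far it must walk to see its whole environment. For a known polygon this is the *watchman route problem*. It is solvable in polynomial time in simple polygons [7], while in polygons with holes it is NP-hard and admits an $O(\log^2 n)$-approximation [12]. In the online version, called *polygon exploration*, the robot learns the polygon only by looking at it. A strategy is *$c$-competitive* if its tour is at most $c$ times as long as the shortest watchman route through the starting point.

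Deng, Kameda and Papadimitriou [5, 6] give a constant-competitive strategy for simple rectilinear polygons and an $O(h)$-competitive strategy for rectilinear polygons with $h$ holes. Hoffmann, Icking, Klein and Kriegel [10] obtain the ratio $26.5$ for arbitrary simple polygons. Albers, Kursawe and Schuierer [1] prove a lower bound of $\Omega(\sqrt h)$ that holds already in the rectilinear case.

Much less is known when there are holes and the edges have arbitrary directions. A long thin hole can be seen completely from a distance, so the robot cannot always afford to walk around it. Deng *et al.* [5] conjecture that a competitive strategy nevertheless exists for each fixed $h$. The closest result is due to Georges, Hoffmann and Kriegel [8]. They obtain the ratio $(h+c)!$, for a constant $c$, if every hole has its own colour, and they leave the uncoloured problem open even for one hole. The recent constant-competitive algorithm for graph exploration [3] does not settle the question, since here a point need only be seen, and the best place to see it from is unknown.

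**Our Results.** We give a deterministic $O(h+1)$-competitive strategy for polygons with $h$ uncoloured holes, and a matching lower bound. The constant in the upper bound is large and we make no attempt to reduce it. Kalyanasundaram and Pruhs [11] have earlier obtained bounds of linear order for mapping scenes of thin convex obstacles. We prove our lower bound directly so that it applies to the model used here.

We borrow the notion of a tentacle cut from the work of Nilsson and Packer [13] on two-watchman routes. A *tentacle* is a shortest path from a fixed point to a place that sees a given target. Nilsson and Packer replace the task of seeing by the task of reaching the cuts where tentacles end, take limits of tentacles where necessary, and measure lengths against a tentacle, which is at most half the optimum. We make a similar replacement in a partly known polygon. If the strategy of [10] is interrupted after a long walk, then the tentacle cuts known at that moment can only be joined by a long network. The robot can compute this network, and a short barrier that divides the network also divides the work that remains.

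The idea of running the strategy of [10] with a budget in a fenced-off region appears in [8]. We also use the polygon cutting argument of Chazelle [4] and the doubling technique of [2].

Sections 2–4 contain the definitions and the geometric lemmas. Section 5 describes and analyzes the strategy, Section 6 proves the lower bound, and Section 7 concludes.

## 2 Preliminaries

A *polygon* is a compact connected region bounded by finitely many disjoint simple polygonal cycles. The components of its complement are its *obstacles*, and the bounded obstacles are its *holes*. A polygon without holes is *simple*. A *cross-cut* is a simple polygonal path in a polygon that meets the boundary exactly in its two endpoints. It separates the polygon if and only if both endpoints lie on the same boundary cycle.

Two points *see* each other in a polygon $F$ if the segment between them lies in $F$. We write $V_F(X)$, or $V(X)$, for the set of points that see some point of $X$. A *polygonal set* is a finite union of segments, and $|X|$ denotes the length of a path or a polygonal set $X$.

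Throughout, $P$ is a polygon with $h$ holes. As in [8], the starting point $s$ lies on its outer boundary. We let $W^*$ be a shortest watchman route through $s$, which is polygonal [12], and put $\mathrm{OPT}=|W^*|$.

At each position $p$ the robot receives its *view*, the set $V(p)$ with the boundary points marked. Where a line of sight grazes the boundary, the robot can also tell on which side the boundary lies. This follows from the view unless three vertices are collinear. As usual in competitive analysis, we do not restrict the robot's computation.

We use the following result as a black box.

**Theorem A** (Hoffmann *et al.* [10]). *There is a deterministic strategy $\mathcal S$, whose moves depend only on the views it has received, that explores any simple polygon from any boundary point $x$ by a tour at most $26.5$ times as long as the shortest watchman route through $x$.*

We also need some standard facts about visibility; see, e.g., [9]. Let $X$ be a compact connected subset of a simple polygon $Q$.

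- The set $V(X)$ is *relatively convex*: it contains the shortest path in $Q$ between any two of its points.
- The set $Q\setminus V(X)$ has finitely many components, called *pockets*.
- Each pocket is a component of $Q\setminus\ell$ for some maximal segment $\ell\subset Q$ through a point of $X$. The segment of $\ell$ that bounds the pocket is its *window*.

## 3 General Properties of Polygons with Holes

We first determine how long a polygon $F$ with holes can pass for a simple one. An *envelope* of a compact connected set $K\subset F$ is a simple polygon $Q\subset F$ that contains a neighbourhood of $K$ in $F$. If $K$ contains $V_F(\gamma)$ for a path $\gamma$, then the views along $\gamma$ are the same in $Q$ and in $F$.

**Lemma 1.** *If no hole of $F$ lies in a bounded component of $\mathbb R^2\setminus K$, then $K$ has an envelope.*

*Proof.* Join each hole to the unbounded obstacle by a polygonal path that avoids $K$. Delete thin strips around these paths from $F$, and keep the component containing $K$. ∎

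Let $\gamma$ be a path in $F$ and let $U=V_F(\gamma)$. Suppose that a ray of sight from $\gamma$ leaves $F$ at a point $z$. We say that it *hits* the obstacle it enters. If the points just beyond $z$ lie in a bounded component of $\mathbb R^2\setminus U$, we call $z$ a *conflict*. The robot can recognize a conflict, and every conflict lies on the boundary of a hole.

**Lemma 2.** *If there is no conflict, then $U$ does not separate the plane and has an envelope.*

*Proof.* Obtain $F'$ from $F$ by filling in all holes that are never hit. This does not change $U$. By assumption no hole of $F'$ lies in a bounded component of $\mathbb R^2\setminus U$, so $U$ has an envelope in $F'$. Hence $U$ is a simple polygon with its pockets removed, and it does not separate the plane. Now apply Lemma 1 to $F$. ∎

By compactness, an envelope of what has been seen up to some time also contains what is seen slightly later. So if a conflict ever appears, there is a first moment at which it does. Before that moment the views are those of a simple polygon, and it makes sense to run $\mathcal S$ in $F$.

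The next notion is used only in the analysis. A *skeleton* is a connected polygonal set $\Gamma\subset P$ that contains $W^*$ and meets every non-separating cross-cut of $P$.

**Lemma 3.** *There is a skeleton that consists of $W^*$ and at most $2h$ segments.*

*Proof.* Start with $\Gamma=W^*$. Suppose that a non-separating cross-cut $\alpha$ avoids $\Gamma$. It joins two different obstacles that lie in the same face of $\Gamma$.

Cut two copies of $P$ along $\alpha$ and glue them crosswise. This gives a connected double cover of $P$, in which $\Gamma$ has two disjoint lifts. Since $\Gamma$ sees $P$, every point of the cover is joined to one of the lifts by a lifted segment. The points joined to a given lift form a closed set, so some point is joined to both.

In $P$ this yields two segments that, together with a path in $\Gamma$, form a closed curve crossing $\alpha$ an odd number of times. Adding the two segments to $\Gamma$ puts the two obstacles in different faces. There are $h+1$ obstacles, so this happens at most $h$ times. ∎

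**Lemma 4.** *Let $\Gamma$ be a skeleton and let $A\subset P$ be a simple polygon with $\partial A\subset\partial P\cup\Gamma$. Then $\Gamma\cap A$ is connected and sees all of $A$ within $A$.*

*Proof.* Follow a line of sight from a point of $A$ to $W^*$. It either ends in $A$ or leaves $A$ at a point of $\Gamma$. This proves the second claim.

If $\Gamma\cap A$ is disconnected, then two of its points are separated in $A$ by a closed curve or a cross-cut of $A$ that avoids $\Gamma$. A closed curve is impossible because $\Gamma$ is connected. A cross-cut has its endpoints on $\partial P$, so it is also a cross-cut of $P$. Since it avoids the skeleton, it separates $P$. It has points of $\Gamma$ on both sides, which is again impossible. ∎

For $R>0$, let $B_R$ be the axis-parallel square of side $4R$ centred at $s$, and let $M_R$ be the component of $P\cap B_R$ containing $s$. We assume that $\partial B_R$ and $\partial P$ cross transversally wherever they meet. Ties are broken by regarding the square as infinitesimally enlarged.

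The components of $M_R\cap\partial B_R$ are the *gates* at scale $R$. They are cross-cuts of $P$, since $s$ lies on the outer boundary. Their total length is at most $16R$, and any segment in $B_R$ is shorter than $6R$. The closures of the components of $P\setminus M_R$ are the *far components*. A gate is *plain* if the far component behind it is a simple polygon with no other gate.

**Lemma 5.** *(a) At each scale, at most $2h$ gates are not plain. (b) Every point of $M_R$ is joined to any skeleton by a path in $P$ of length at most $22R$.*

*Proof.* (a) Let the $i$th far component have $h_i$ holes and $k_i$ gates. Comparing Euler characteristics gives $1-h\le 1+\sum_i(1-h_i-k_i)$, that is, $\sum_i(h_i+k_i-1)\le h$. Unless $h_i=0$ and $k_i=1$, we have $k_i\le 2(h_i+k_i-1)$.

(b) Follow a line of sight from the point towards $W^*$. If it stays in $B_R$, we are done. Otherwise it leaves $B_R$ through a gate $g$ and does not return. If $g$ separates $P$, then $W^*$ has points on both sides of $g$ and so meets it. If not, the skeleton meets $g$ by definition. In both cases we continue along $g$. ∎

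## 4 Tentacles and Nets

In this section $Q$ is a simple polygon, $\gamma$ is a path in $Q$ that starts at $x\in\partial Q$, and $U=V(\gamma)$.

Following [13], the *tentacle* from $x$ to a point $y$ is the shortest path from $x$ to $V(y)$. If $x$ does not see $y$, then $x$ lies in a pocket of $V(y)$, and the tentacle ends on the window of that pocket. This window is the *tentacle cut* $\kappa(y)$. A connected set containing $x$ sees $y$ if and only if it meets $\kappa(y)$. If $y\in U$, then $\gamma$ meets $\kappa(y)$, and so $\kappa(y)\subset U$.

We also need a cut for each pocket $G$ of $U$, although the robot knows no point of $G$. As with the edge restricted tentacles of [13], the right object is a limit, taken here as the target approaches the window from inside $G$. We define it explicitly.

Let $\ell$ be a maximal segment through a point $p\in\gamma$ that contains the window of $G$. The point $p$ is not on the window, because it sees a neighbourhood of itself. Choose coordinates so that $\ell$ is horizontal, $G$ lies locally above the window, and $p$ lies to its left. Let $v$ be the left endpoint of the window.

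Call a point of $\ell$ *free* if $Q$ contains a lower half-disc centred at that point. An edge leaves $v$ upwards and $\ell$ passes through $v$, so $v$ is free. Let $u$ be the first point to the left of $v$ that is not free. The *tentacle cut of $G$* is $\kappa(G)=[u,v]$. It lies in $U$, and the robot can determine it from what it saw at $p$.

**Lemma 6.** *(a) A compact connected set $X\ni x$ that sees some point of $G$ meets $\kappa(G)$. (b) Every point of $\kappa(G)$ is joined by arbitrarily short paths to points that see some point of $G$.*

*Proof.* At $u$ the boundary leaves $\ell$ downwards, and all points of $(u,v]$ are free. Hence $Q$ contains a thin trapezoid $\Delta$ below $\ell$ whose left side lies on the boundary and whose top side runs from $u$ to slightly beyond $v$. Every point of $\Delta\setminus\kappa(G)$ sees a point of $G$ through the part of the window on this top side. This proves (b).

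Let $L$ be the component of $Q\setminus\kappa(G)$ that contains $\Delta\setminus\kappa(G)$. Then $G\subset L$. Since $Q$ is simple and $u,v\in\partial Q$, all points of $L$ sufficiently close to $\kappa(G)$ lie in $\Delta\cup G$. It follows that these points see into $G$, and also that $p\notin L$. The path $\gamma$ contains $p$ and sees no point of $G$, so it cannot enter $L$. In particular $x\notin L$.

A segment in $Q$ that starts in $G$ cannot leave $L\cup\kappa(G)$. To do so it would have to meet both the window and $\kappa(G)$. It does not run along $\ell$, so it can meet both only at $v$. There it continues into $\Delta$ and never meets $\ell$ again.

Thus $X$ meets $L\cup\kappa(G)$. As $X$ is connected and $x\notin L$, it meets $\kappa(G)$. ∎

**Definition.** A *net* for $\gamma$ is a connected polygonal set in $Q$ that contains $x$, sees all of $U$, and meets $\kappa(G)$ for every pocket $G$ of $U$. We let $\lambda$ be the infimum of the lengths of the nets contained in $U$.

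The nets contained in $U$ do not depend on what lies inside the pockets. The robot therefore knows these nets, and it knows $\lambda$.

**Lemma 7.** *Every net in $Q$ has length at least $\lambda$.*

*Proof.* Let $X$ be a net. Replace each component of $X\setminus U$ by the shortest segment of the corresponding window that contains the points where the component is attached. The result is connected, lies in $U$, contains $X\cap U$, and is no longer than $X$. The cuts $\kappa(y)$ for $y\in U$ and the cuts $\kappa(G)$ all lie in $U$, so the result still meets them and is a net. ∎

**Lemma 8.** *If $\gamma$ is an initial part of the tour of $\mathcal S$ in $Q$, then $|\gamma|\le 53\lambda$.*

*Proof.* Let $X\subset U$ be a net and let $\varepsilon>0$. By Lemma 6(b), we can attach paths of total length at most $\varepsilon$ to $X$ so that the resulting set $X'$ sees a point in every pocket. Outside $U$, we take these paths to run in the interior of $Q$. The set $V(X')$ is relatively convex and contains $U$, so it contains a thin triangle erected on each window inside the corresponding pocket.

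For each pocket $G$, let $C_G$ be the convex hull of this triangle and $X'\cap G$. If the attached paths are short and the triangle is thin, then $C_G$ is a convex cap on the window, and the rest of its boundary is a cross-cut of $Q$ inside $G$. Hence $Q'=U\cup\bigcup_G C_G$ is a simple polygon. By relative convexity, $X'\subset Q'\subset V(X')$. Since the caps are convex, a segment of $Q$ with both ends in $Q'$ lies in $Q'$. Traversing $X'$ twice therefore gives a watchman route for $Q'$ through $x$ of length at most $2(|X|+\varepsilon)$.

The new edges of $Q'$ meet $U$ only in points of $\partial Q$, so the views along $\gamma$ are the same in $Q'$ and in $Q$. Thus $\gamma$ is also an initial part of the tour of $\mathcal S$ in $Q'$, and Theorem A gives $|\gamma|\le 53(|X|+\varepsilon)$. ∎

The last lemma of this section says that a nearly shortest net can be long only in regions that are expensive to see.

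**Lemma 9.** *Let $W$ be a net with $|W|\le\lambda+\delta$, and let $A\subset Q$ be a simple polygon. Let $Y\subset A$ be a connected polygonal set that sees all of $A$, contains the frontier of $A$ in $Q$, and contains $x$ if $x\in A$. Then $|W\cap A|\le|Y|+\delta$.*

*Proof.* We may assume that $W$ meets $A$. Then $X=(W\setminus A)\cup Y$ is connected and contains $x$. We show that it is a net.

The points of $U\cap A$ are seen from $Y$. A point of $U\setminus A$ is seen from $W$, either from outside $A$ or along a segment that meets the frontier of $A$. So $X$ sees $U$.

Now consider a pocket $G$. If $\kappa(G)$ is disjoint from $A$, then $W\setminus A$ meets it. If it meets the frontier of $A$, then $Y$ meets it. Otherwise its endpoint $v$ lies in $A$ and off the frontier, so $A$ contains points of $G$. These are seen from $Y$, and $X$ meets $\kappa(G)$ by Lemma 6(a).

Lemma 7 now gives $\lambda\le|X|\le|W|-|W\cap A|+|Y|$. ∎

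## 5 The Strategy

The robot maintains a family of disjoint polygons called *rooms*, and it has seen everything outside them. At first $P$ is the only room. Each *round* deals with one room $F$, which is either seen completely and discarded, or split.

To *split* $F$, the robot chooses a connected polygonal set $Z\subset F$, called a *barrier*, and removes a thin open strip around it. The components that remain are the *children* of $F$, and they replace $F$ in the family. The frontier of the strip in $F$ consists of *doors*, and the robot walks along all of them. Inside a room it treats doors as walls. The strip is always chosen within the region seen from $Z$.

Our barriers touch $\partial F$ in two to four points and leave at most four children. If $Z$ touches $j$ different boundary cycles, then the strip merges $j$ obstacles, and the children together have $j-1$ fewer holes than $F$.

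Let $R_0>0$ be a known lower bound on $\mathrm{OPT}$. The *scale* $r(F)$ of a room is the least number $2^iR_0$, with integer $i\ge0$, that is at least the distance in $P$ from $s$ to $F$.

> **Strategy Explore**
>
> 1. Find $R_0$ as in Section 5.1. Let $P$ be the only room.
> 2. While some point of $P$ has not been seen, perform the following round.
>    - (a) Walk from $s$ along a shortest path to the nearest point $x$ of any room. Let $F$ be that room, $R=r(F)$ and $m=220R$.
>    - (b) Run $\mathcal S$ in $F$ from $x$ until all of $F$ has been seen or its path $\gamma$ has length $636m$.
>    - (c) If $F$ has been seen, discard it. Otherwise choose a barrier by the *balancing rule*.
>    - (d) If a conflict appears during (b) or (c), stop at once and choose the barrier by the *conflict rule* instead.
>    - (e) If a barrier was chosen, split $F$. Return to $s$.

In (d), conflicts refer to $F$ and to the robot's whole path in this round since it reached $x$.

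### 5.1 Establishing the Scales

If $s$ sees all of $P$, there is nothing to do. Otherwise the robot picks $\rho$ so small that $P\cap B_\rho$ is a sector with apex $s$. It traverses the single gate at each of the scales $\ldots,\rho/4,\rho/2,\rho$, in alternating directions, and passes from one to the next along an edge at $s$. This is the usual way to start a doubling search without a lower bound. The path is fixed in advance and has length $O(t)$ up to scale $t$.

If $W^*\subset B_t$, then $s$ and the gate at scale $t$ together see $P$. So if something is still unseen after scale $t$, then $\mathrm{OPT}\ge t$. By compactness this is the case for all sufficiently small $t$. The robot therefore either sees all of $P$ at cost $O(\mathrm{OPT})$, or it obtains the lower bound $R_0=\rho$ at cost $O(R_0)$.

**Lemma 10.** *The scales of successive rounds never decrease and never exceed $\mathrm{OPT}$.*

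*Proof.* A child is no nearer to $s$ than its parent, which gives the first claim. At the start of a round some room contains an unseen point $y$. A line of sight from $y$ to $W^*$ meets no door, since the robot has walked along all doors. Hence $W^*$ meets that room, whose distance from $s$ is then at most $\mathrm{OPT}/2$. So $R=R_0$ or $R<\mathrm{OPT}$. ∎

The path in (a) runs outside the rooms and is therefore known to the robot. Its endpoint $x$ lies in $M_R$ and on the outer boundary of $F$, and $x$ is either $s$ or a point of a door.

Every barrier chosen at scale $R$ will lie in $M_R$ and meet $\partial B_R$ only in whole gates. We keep its strip away from the rest of $\partial B_R$. Consequently, when a path from $x$ in $F$ first reaches $\partial B_R$, it does so on a gate that no earlier strip has touched. If that gate is plain, the far component behind it is also untouched and lies in $F$.

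### 5.2 Choosing the Barriers

**The balancing rule.** Here $\gamma$ has length $636m$ and there has been no conflict. Let $U=V_F(\gamma)$. Lemma 8, applied in an envelope of $U$, gives $\lambda\ge12m$. The robot computes a net $W\subset U$ with $|W|\le\lambda+R$, and a connected subset $W_0\ni x$ of $W$ of length $12m$. It walks along $W_0$ and along every component of $F\cap\partial B_R$ that meets $W_0$. It then chooses a barrier $Z$ as in the next lemma and walks along $Z$.

**Lemma 11.** *If no conflict appears, the robot can find a barrier $Z$ with $|Z|\le22R$ of one of the following two kinds.*

1. *$Z$ is a gate, and the component of $F\setminus Z$ on its outer side contains length at least $204R$ of $W$.*
2. *$Z$ consists of a segment $\sigma$ and the at most two gates on which $\sigma$ ends. On each side of $\sigma$, the adjacent component of $F\setminus Z$ contains length at least $204R$ of $W$.*

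*Proof.* Let $Q$ be an envelope of everything seen in $F$ in this round so far, and let $N$ be the component of $Q\cap B_R$ containing $x$. Call the components of $N\cap\partial B_R$ *exits*. Each exit separates $Q$. Its *load* is the length of the part of $W_0$ on it or beyond it.

An exit with positive load meets $W_0$. The robot has walked along it, so it is a whole gate, and its load is determined by the way $W_0$ crosses it. If some load is at least $m$, we take that gate as $Z$. At least $m-16R=204R$ of $W_0$ lies strictly beyond it, which gives the first kind.

Otherwise, define a measure on $N$ of total mass $12m$. It consists of length along $W_0\cap N$ off the exits, together with the load of each exit placed at one point of that exit. Choose a generic direction and contract each maximal segment of $N$ in that direction to a point. This gives a tree of maximum degree at most three, on which every atom of the measure is smaller than $m$.

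At a centroid of the tree, every branch has mass at most $6m$, and the heaviest branch has mass more than $11m/3$. A generic segment $\sigma$ just inside this branch therefore has mass more than $3m$ on each side.

The set formed by $W_0\cap N$ and the loaded exits is connected and carries all the mass. So $\sigma$ meets this set and has been seen, and the mass on each side of $\sigma$ is determined by the way it crosses the set. The robot can thus find such a segment. Let $Z$ consist of $\sigma$ and the gates on which it ends. Then $|Z|\le 6R+16R$.

Discard the at most two loads that belong to gates of $Z$. More than $m$ remains on each side. A gate of $Z$ that meets $W_0$ is itself an exit, so the part of $W_0$ beyond any other exit avoids $Z$. Hence the remaining mass on each side comes from a part of $W_0$ that lies in the component of $F\setminus Z$ adjacent to that side of $\sigma$. ∎

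We make the strip so thin that each of these parts of $W$ loses at most $R$ of its length to it.

**The conflict rule.** Let $z$ be a conflict. Let $\pi$ be the path that follows the robot's track from $x$ to a point that sees $z$, and then follows the line of sight to $z$. The part of $\pi$ inside $B_R$ has length $O(R)$.

The robot returns to $x$ and follows $\pi$. Whenever it reaches a gate $g$, it walks along all of $g$ and goes to the last point of $\pi$ on $g$. If $\pi$ continues from there into the interior of $B_R$, the robot goes on, and otherwise it stops. After a walk of length $O(R)$ it ends either at $z$, or on a gate $g$ such that the rest of $\pi$ starts on the outer side of $g$ and never returns to $g$.

The robot has seen a neighbourhood of this walk. It can therefore choose a simple polygonal path of length $O(R)$ from $x$ to $z$, respectively to $g$, that lies in the interior of $F\cap B_R$ except for its endpoints. The barrier is this path, together with $g$ in the second case.

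### 5.3 Competitive Analysis of the Strategy

A round at scale $R$ costs $O(R)$, so it remains to bound the sum of the scales. Call a splitting round *exceptional* if its barrier contains a gate that is not plain or touches two different boundary cycles of $F$. The other splitting rounds are *regular*.

**Lemma 12.** *Every round with a conflict is exceptional. The scales of the exceptional rounds sum to at most $5h\cdot\mathrm{OPT}$.*

*Proof.* In a round with a conflict $z$, the barrier touches the outer boundary of $F$ at $x$, and $z$ lies on a hole. If the barrier ends at $z$ or contains a gate that is not plain, the round is exceptional. Otherwise it contains a plain gate $g$, and the rest of $\pi$ lies in the far component $D$ behind $g$. As $D$ is a simple polygon, the part of $\partial D$ on $\partial F$ is connected. It contains $z$ and the endpoints of $g$, so the barrier also touches the hole.

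The total number of holes in all rooms starts at $h$ and never increases. Hence at most $h$ barriers touch two different cycles, and each has scale at most $\mathrm{OPT}$. A gate belongs to at most one barrier, so by Lemma 5(a) there are at most $2h$ further exceptional rounds at each scale. The distinct scales sum to at most $2\,\mathrm{OPT}$. ∎

For the analysis we maintain a skeleton $\Gamma$ that contains all doors. We start with the skeleton of Lemma 3. In each splitting round we add the barrier $Z$, the new doors, short links from these doors to $Z$, and a path from $Z$ to the old skeleton given by Lemma 5(b). For a thin strip the added length is at most $3|Z|+23R$. This is at most $89R$ in a regular round and $O(R)$ in an exceptional one.

After this addition, call a child $A$ *heavy* if it has a hole or if $|\Gamma\cap A|\ge200R$.

**Lemma 13.** *A regular round at scale $R$ creates two heavy children, or one heavy child of scale at least $2R$.*

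*Proof.* By Lemma 12 there was no conflict, so Lemma 11 applies. If $Z$ is of the first kind, it is a plain gate, and the child beyond it is at distance at least $2R$ from $s$. If $Z$ is of the second kind, we extend $\sigma$ along its gates to a closed curve or to a cross-cut of $F$ with both ends on the same cycle. This shows that the children on the two sides of $\sigma$ are different. Each of the children just named contains length at least $203R$ of $W$. We show that any such child $A$ is heavy, and we may assume that $A$ is simple.

Let $U^+$ be the part of $F$ seen during (b) and (c). It contains $U$ and the strip. By Lemma 2, every hole of $F$ is joined to the unbounded obstacle by a path that avoids $U^+$.

Let $O$ be the only obstacle of $F$ that $Z$ touches. The single cycle $\partial A$ consists of new doors and pieces of $\partial O$. So a path avoiding $U^+$ can enter and leave $A$ only by way of $O$. If we reroute the path inside $O$ between its first and last visit to $O$, it avoids $A$ as well. By Lemma 1, $U^+\cup A$ has an envelope $Q$, and $W$ is a net in $Q$.

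By Lemma 4, the set $Y=\Gamma\cap A$ is connected and sees $A$. It contains the doors of $A$, and it contains $x$ if $x\in A$. Lemma 9 with $\delta=R$ gives $203R\le|W\cap A|\le|\Gamma\cap A|+R$. ∎

**Lemma 14.** *The scales of all rounds sum to $O((h+1)\,\mathrm{OPT})$.*

*Proof.* The segments of Lemma 3 may be very long, so we count only their parts near $s$. Let $\mathcal B$ be the axis-parallel square of side $420\,\mathrm{OPT}$ centred at $s$. For a room $F$ with $h(F)$ holes, put
$$w(F)=|\Gamma\cap F\cap\mathcal B|+200\,h(F)\,\mathrm{OPT},$$
and define
$$\Phi=\sum_{\text{rooms }F}\max\{0,\;w(F)-100\,r(F)\}.$$
By Lemma 3, initially $\Phi=O((h+1)\,\mathrm{OPT})$.

Every heavy child $A$ has $w(A)\ge200R$. If $A$ has a hole, this follows from $R\le\mathrm{OPT}$. Otherwise $\Gamma\cap A$ is connected and contains a new door, which lies in or next to $B_R$. So either $\Gamma\cap A$ lies in $\mathcal B$, or it contains a path in $\mathcal B$ longer than $200\,\mathrm{OPT}$.

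Consider a splitting round. The addition to $\Gamma$ raises $\Phi$ by at most the added length, since the rooms are disjoint. Next $F$ is replaced by its children. Their weights sum to at most $w(F)$ and their scales are at least $R$, so this does not raise $\Phi$.

In a regular round, Lemma 13 gives more. With two heavy children, the amount $100R$ is subtracted in full twice. With a heavy child of scale at least $2R$, at least $200R$ is subtracted for that child. In both cases the children contribute at most $w(F)-200R$, whereas $F$ contributed $w(F)-100R$.

Thus a regular round lowers $\Phi$ by at least $100R-89R=11R$, and an exceptional round raises it by $O(R)$. Discarding a room does not raise it. Since $\Phi\ge0$, Lemma 12 shows that the scales of all splitting rounds sum to $O((h+1)\,\mathrm{OPT})$.

Finally, every discarded room other than $P$ is one of at most four children of a splitting round at some scale $R$. In that round the robot reached the child from $s$ by a path of length $O(R)$, so the child has scale $O(R)$. ∎

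Every scale is at least $R_0$, so there are finitely many rounds, and the strategy stops only when it has seen $P$. We have proved the following.

**Theorem 1.** *The strategy Explore is $O(h+1)$-competitive for polygons with $h$ holes. It is deterministic and does not need to know $h$.*

## 6 A Matching Lower Bound

**Theorem 2.** *For every deterministic strategy and every $h\ge6$, there is a polygon with at most $h$ holes on which the ratio is at least $(\lfloor h/3\rfloor-1)/10$.*

*Proof.* Let $k=2\lfloor h/3\rfloor$, $X=4^{k+1}k$ and $p=(0,2k)$. Let $f$ be the line through $(X,0)$ and $(0,k)$, and let $\ell_t$ be the line $x=-t(2k-y)$ through $p$. For a small $\delta>0$, we start from the union of the following convex pieces.

- The *hall* is $[-X,X+1]\times[-1,0]$, and $s=(X+1,0)$.
- The *chamber* consists of the points on or above $f$ with $0\le y\le2k-\delta$ and $x\le X+1$.
- For $i=1,\dots,k$, *corridor $i$* lies between $y=0$ and $f$. Its vertical walls pass through the points where $\ell_{4^i}$ meets $y=1$ and $f$.
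- The *notch* is the triangle with apex $p$ bounded by $\ell_1$, $\ell_{4^{k+2}}$ and $y=2k-\delta$.

Corridor $i$ lies in the range $-2\cdot4^ik<x\le-4^ik/2$, where $f$ has height between $k$ and $3k/2$. So the corridors are disjoint and the polygon has $k$ holes. The cones from $p$ over the upper openings of the corridors meet only in $p$ and lie inside the angle of the notch.

A point of height at most $k$ sees $p$ only if it lies in a corridor at height at least $1$. For small $\delta$, the point $a_i$ at height $2$ on the left wall of corridor $i$ sees the whole notch. We compress the polygon horizontally to width $1$, which changes neither visibility nor heights. Let $\mu$ be a line through $p$ that separates the first $k/2$ cones from the others.

A corridor becomes *tested* when the robot first reaches height $1/2$ in it. A *cap* is the part of the notch above a horizontal line. The adversary maintains a cap that contains no hole and has two properties.

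1. The whole cap is seen from $a_i$ for every untested corridor $i$.
2. No point of the cap is seen from a point of height at most $k$, except possibly from above height $1/2$ in an untested corridor.

The viewpoints that are forbidden to see the cap in (2) form a compact set that does not see $p$. So a suitable cap exists initially.

When corridor $i$ is tested, the adversary places a thin triangular hole, a *mask*, inside the cap. The mask crosses cone $i$ completely and meets no other cone. Its bottom side is horizontal and its two long sides are nearly parallel to $\mu$. We place it so close to $p$ that the lines through the long sides separate the points $a_j$ in the same way as $\mu$. By (2), the mask changes no earlier view.

Now $p$ is hidden from corridor $i$ and is still seen from every untested $a_j$. By compactness, a smaller cap above the mask satisfies (1) and (2) again.

The adversary stops when $k/2-1$ corridors have been tested or the robot has reached height $k$. One of these must happen, because $p$ remains unseen until then. In either case the robot's tour has length at least $k/2-1$. The polygon has fewer than $3k/2\le h$ holes.

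When the adversary stops, each side of $\mu$ still has an untested corridor. Let $a$ and $b$ be the points $a_j$ of two such corridors. A tour that traverses the top of the hall and visits $a$ and $b$ has length at most $10$, and it sees everything outside the notch.

A point of the notch outside the first cap lies below all masks and is seen from $a$. For any other point $q$ of the notch, consider the last cap that contains it. By (1), the masks placed before that cap hide $q$ from neither $a$ nor $b$. The next mask hides $q$ from at most one of them, because $q$ lies in one of the three closed outer half-planes of the mask, and each of these contains $a$ or $b$. All later masks lie above $q$. So the tour sees $q$, and $\mathrm{OPT}\le10$. ∎

## 7 Conclusions

The deterministic competitive ratio for exploring polygons with at most $h$ holes is $\Theta(h+1)$. This confirms the conjecture of Deng, Kameda and Papadimitriou. Since colours do not help against the adversary of Section 6, it also replaces the factorial bound in the coloured model by a tight one.

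Our constant is far too large for practical use, and for one hole the gap to the lower bound of $2.618$ from [8] is wide. The adversary in Theorem 2 is adaptive, so our results also leave open whether a randomized strategy can achieve a sublinear ratio.
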